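# Digits of primes: polynomials of every degree, any number of bases, and algebraic bases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Möbius function is orthogonal to every polynomial phase of bounded degree in the digits of an integer, uniformly in the coefficients, and we prove the corresponding prime number theorem. This settles the bounded-degree case of a question of Kalai. We also prove, with a power saving, that the digit sums of primes in any number of distinct bases are jointly equidistributed. Finally, we prove the theorems of Drappeau and Hanna for *rational* primes in every non-degenerate algebraic base.

## 1. Introduction

Write $e(x)=e^{2\pi ix}$, let $\|x\|$ be the distance from $x$ to $\mathbb Z$, and let $\varepsilon_j(n)$ be the digits of $n$. The Thue–Morse and Rudin–Shapiro sequences come from the polynomials $\sum\varepsilon_j$ and $\sum\varepsilon_j\varepsilon_{j+1}$. They are test cases for the expectation that the digits of an integer are independent of its factorization.

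### Previous results

These are the best results known to me. All references are quoted from memory.

* **Polynomials in the digits.** Kalai asked whether $\mu$ is uncorrelated with all low-degree polynomials over $\mathbb F_2$ in the binary digits. Bourgain [B] settled degree one, following Mauduit–Rivat [MR1] and Green [G]. In higher degree, special families were known: Rudin–Shapiro and block-counting functions [MR2, H], automatic sequences [M], and semimultiplicative sequences [K2]. General quadratic polynomials were open.
* **Several bases.** Mauduit and Rivat [MR1] treated the digit sum of primes in one base. Drmota, Mauduit and Rivat [DMR] treated two coprime bases. Three bases were open.
* **Algebraic bases.** Drappeau and Hanna [DH] treated the prime elements of a principal ring of integers. They left open the much sparser case of rational primes.

### New results

A function is *1-bounded* if its modulus is at most 1. We say that a 1-bounded $F:\mathbb Z_{\ge0}\to\mathbb C$ has **complexity at most $D$ in base $q$** if the following holds. For every $J$ and every partition of the digit positions into $J$ intervals, $F$ is a sum of at most $D^J$ finite products of 1-bounded factors, each factor depending only on the digits in at most $D$ of the intervals.

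There are two basic examples.

1. A *polynomial phase* $e(P(\varepsilon_0,\dots,\varepsilon_{\nu-1}))$, where $P$ is any real polynomial of degree at most $D$ in any number of variables. One product suffices.
2. The 1-bounded output of a $D$-state machine reading the digits in order, even with position-dependent transitions. Here one sums over the states at the cuts. This covers automatic sequences and, with $D=2$, the cutoff $1_{n\le X}$.

Let $c_v(n)=\sum_{a \bmod v,\ (a,v)=1}e(an/v)$ be the Ramanujan sum.

**Theorem 1.** *Fix integers $q_1,\dots,q_r\ge2$ and $D\ge1$, and fix $A>0$. Let $F=F_1\cdots F_r$, where $F_i$ has complexity at most $D$ in base $q_i$. Then, uniformly in $F$,*
$$\sum_{n\le X}\mu(n)F(n)\ll \frac X{(\log X)^A}.$$
*If $R=(\log X)^{A'}$ with $A'$ fixed and sufficiently large, then also*
$$\sum_{n\le X}\Lambda(n)F(n)=\sum_{v\le R}\frac{\mu(v)}{\varphi(v)}\sum_{n\le X}c_v(n)F(n)+O\Big(\frac X{(\log X)^A}\Big).$$

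In particular, for every fixed $D$,
$$\max_{\substack{P\in\mathbb F_2[x_0,\dots,x_{\nu-1}]\\ \deg P\le D}}\Big|\sum_{1\le n<2^\nu}\mu(n)(-1)^{P(\varepsilon_0(n),\dots,\varepsilon_{\nu-1}(n))}\Big|\ll_{D,A}\frac{2^\nu}{\nu^A}.$$
Also, $\mu$ is orthogonal to every product of automatic sequences in arbitrary bases.

The second theorem gives a power saving and allows algebraic bases. A **number system** consists of the ring of integers $\mathcal O$ of a number field $K$, an element $q\in\mathcal O$ all of whose conjugates have modulus greater than 1, and a complete residue system $\mathcal D\ni0$ modulo $q$. Let $\mathcal M$ be the set of finite sums $\sum_{j\ge0}\varepsilon_jq^j$ with $\varepsilon_j\in\mathcal D$. We require either that $\mathcal M=\mathcal O$, as in [DH], or that the system is an ordinary integer base, so that $\mathcal M=\mathbb Z_{\ge0}$.

A function $f:\mathcal M\to\mathbb R$ is **block-additive** if, for some block length $t$,
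$$f(x)=\sum_{j\ge0}\phi(\varepsilon_{j-t+1}(x),\dots,\varepsilon_j(x)),$$
where $\phi(0,\dots,0)=0$ and $\varepsilon_j=0$ for $j<0$.

**Theorem 2.** *For $1\le i\le r$, let $f_i$ be block-additive in a number system $(\mathcal O_i,q_i,\mathcal D_i)$ with field $K_i$. Assume that:*

1. *$q_1$ is non-degenerate, meaning that $\mathbb Q(q_1^a)=K_1$ for all $a\ge1$;*
2. *for $i\ge2$, no positive power of $q_i$ is conjugate over $\mathbb Q$ to a positive power of $q_1$;*
3. *$f_1$ is not additive modulo 1 on $\mathcal M_1$.*

*Then there is $\eta>0$ such that, uniformly in $\vartheta\in\mathbb R$,*
$$\sum_{n\le X}\Lambda(n)\,e\big(f_1(n)+\dots+f_r(n)+\vartheta n\big)\ll X^{1-\eta}.$$
*The same holds with $\mu$ in place of $\Lambda$.*

**Corollary 3.** *Let $q_1,\dots,q_r\ge2$ be any distinct integers, let $s_q$ be the digit sum in base $q$, and suppose $\gcd(m_i,q_i-1)=1$ for each $i$. There is $\eta>0$ such that, for all $a_1,\dots,a_r$,*
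$$\#\{p\le X:\ s_{q_i}(p)\equiv a_i\ (\mathrm{mod}\ m_i)\text{ for all }i\}=\frac{\pi(X)}{m_1\cdots m_r}+O(X^{1-\eta}).$$

**Corollary 4.** *Suppose $\mathcal M=\mathcal O$ and $q$ is non-degenerate. If a block-additive $f$ takes an irrational value, then $f(p)$ is equidistributed modulo 1 as $p$ runs in increasing order through the rational primes in any reduced residue class. If $K/\mathbb Q$ is Galois and has inert primes, the same holds along the inert primes.*

Corollary 4 covers the functions in Theorems 1 and 2 of [DH], with no assumption on the class number. Some condition on $q$ is necessary. In base $\sqrt{-2}$ with digits $\{0,1\}$, rational integers have zeros in all odd positions, so the Rudin–Shapiro function vanishes on $\mathbb Z$.

The implied constants are ineffective. I do not treat Kalai's question for degree growing with $\nu$, or the inertness condition in non-Galois fields.

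### Inputs and credit

Besides classical prime number theory, we use two results. For $f$ supported on an interval of $N$ integers, put $\Delta_hf(n)=f(n)\overline{f(n+h)}$. For a vector $h$, let $\Delta_h=\Delta_{h_1}\cdots\Delta_{h_t}$, and define
$$U_t(f)=N^{-t-1}\sum_{n\in\mathbb Z}\sum_{h\in\mathbb Z^t}\Delta_hf(n).$$

**(G)** *For fixed $t\ge2$ and $A>0$, one has $U_t(\mu1_{[1,N]})\ll(\log N)^{-A}$.*

This is due to Leng [L], using the inverse theorem of Leng–Sah–Sawhney [LSS]. By the triangle inequality for Gowers norms, it also holds for $\mu1_I$, uniformly over intervals $I\subset[1,N]$. The qualitative answer to Kalai's question needs only the bound $o(1)$ of Green–Tao and Green–Tao–Ziegler [GT, GTZ], as shown at the end of §4.

**(E)** (Evertse [E, Theorem 1].) *Let $S$ be a finite set of places of a number field, containing the infinite places. Normalize absolute values so that $H(\mathbf x)=\prod_v\max_i|x_i|_v$ is the absolute height. For fixed $n$, only finitely many projective points have $S$-integral coordinates satisfying $x_0+\dots+x_n=0$, with no vanishing nonempty proper subsum, and*
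$$\prod_{v\in S}\prod_i|x_i|_v\le H(\mathbf x)^{1/2}.$$

Theorem 1 uses (G), and Theorem 2 uses (E).

Both proofs remove groups of digits by repeated differencing. I take this idea from Spiegelhofer [S], who combined it with Konieczny's Gowers norm estimates [K1]. Concatenation of box norms originates with Tao and Ziegler [TZ], and its quantitative form with Peluse and Prendiville. The proof of Lemma 5 follows the approach of Kuca and of Kravitz–Kuca–Leng [KKL]. The gap argument in §3 is related to one of Harman and Kátai, used in [G]. Drmota and Spiegelhofer have used the subspace theorem for digit sums in two bases.

## 2. Box norms and concatenation

Let $\mathcal C$ denote complex conjugation. Let $v_1,\dots,v_k$ be independent finitely valued random variables, and let $b_s(v)$ be 1-bounded and not depend on $v_s$. Applying Cauchy–Schwarz $k$ times gives the standard box inequality
$$\Big|\mathbb E_v\,g(v)\prod_sb_s(v)\Big|^{2^k}\le\mathbb E_{v^0,v^1}\prod_{\omega\in\{0,1\}^k}\mathcal C^{|\omega|}g(v_1^{\omega_1},\dots,v_k^{\omega_k}),\tag{1}$$
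where $v^0,v^1$ are independent copies of $v$.

In this section, functions $f,g$ are 1-bounded and supported on an interval of $N$ integers. The $\sigma$'s are symmetric probability measures on $\mathbb Z\cap[-2N,2N]$. For $k\ge1$, put
$$\square(f;\sigma_1,\dots,\sigma_k)=\mathbb E_{h_s\sim\sigma_s*\sigma_s}\frac1N\sum_n\Delta_hf(n)\in[0,1].$$
For the empty list, put $\square(f)=|N^{-1}\sum f|=U_1(f)^{1/2}$. If $b_s(n,h)$ is 1-bounded and does not depend on $h_s$, then (1) and Hölder's inequality give
$$\frac1N\sum_n\mathbb E_{h_s\sim\sigma_s}f\Big(n+\sum_sh_s\Big)\prod_sb_s(n,h)\ll_k\square(f;\sigma_1,\dots,\sigma_k)^{1/2^k}.\tag{2}$$

**Lemma 5.** *Let $m$ be a finitely valued random parameter, and let $K\ge1$. Suppose that, for $1\le s\le k$, the measures $\sigma_{s,m}$ have nonnegative Fourier transforms and*
$$\sum_h\big(\mathbb E_m\sigma_{s,m}(h)\big)^2\le K/N.$$
*Then there are $t\ge2$, $C>0$ and $0<c\le1$, depending only on $k$, such that*
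$$\mathcal B_k(f):=\mathbb E_m\square(f;\sigma_{1,m},\dots,\sigma_{k,m})\ll_kK^CU_t(f)^c.$$

*Proof.* Write $\vec\sigma_m=(\sigma_{1,m},\dots,\sigma_{k-1,m})$. Cauchy–Schwarz in $n$ removes the factor $f(n)$ and gives
$$\mathcal B_k(f)^2\le\mathbb E_{m,m'}\mathbb E_{h,h'}\frac1N\sum_n\prod_{\omega\ne0}\mathcal C^{|\omega|}\Big(f(n+\omega\cdot h)\overline{f(n+\omega\cdot h')}\Big).$$
Here $h_s\sim\sigma_{s,m}^{*2}$ and $h'_s\sim\sigma_{s,m'}^{*2}$.

Fix $h_k,h_k'$ and put $u=h_k-h_k'$. The factor with $\omega=(0,\dots,0,1)$ is a translate of $\Delta_uf$. For $s<k$, write $h_s=b_s-a_s$ and $h'_s=b'_s-a'_s$, using independent variables of laws $\sigma_{s,m}$ and $\sigma_{s,m'}$ respectively. Fix the $b_s,b_s'$, and replace $n$ by $n+\sum_{s<k}(a_s+a_s')$.

Each remaining copy of $f$ has $\omega_s=1$ for some $s<k$, so it now omits $a_s$ or $a'_s$. Hence (2) gives
$$\mathcal B_k(f)^2\ll\mathbb E_{m,m'}\sum_u\pi_{m,m'}(u)\,\square(\Delta_uf;\vec\sigma_m,\vec\sigma_{m'})^{1/4^{k-1}},$$
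where $\pi_{m,m'}=\sigma_{k,m}^{*2}*\sigma_{k,m'}^{*2}$. Since the Fourier transforms lie in $[0,1]$, Parseval's identity gives
$$\mathbb E_{m,m'}\sum_u\pi_{m,m'}(u)^2\le\mathbb E_{m,m'}\int_0^1\widehat\sigma_{k,m}\widehat\sigma_{k,m'}\le K/N.$$
By Hölder and Cauchy–Schwarz,
$$\mathcal B_k(f)^{4^k}\ll\frac KN\sum_{|u|<N}\mathbb E_{m,m'}\square(\Delta_uf;\vec\sigma_m,\vec\sigma_{m'}).\tag{3}$$

For $k=1$, the right side is $\ll KU_2(f)^{1/2}$. For $k\ge2$, apply the induction hypothesis twice, together with Jensen's inequality:
$$\begin{aligned}\mathbb E_{m,m'}\square(g;\vec\sigma_m,\vec\sigma_{m'})&=\mathbb E_{m'}\mathbb E_{h'}\mathcal B_{k-1}(\Delta_{h'}g)\\&\ll K^C\big(\mathbb E_{m'}\mathbb E_{h'}U_t(\Delta_{h'}g)\big)^c\\&=K^C\Big(N^{-t}\sum_{v\in\mathbb Z^t}\mathcal B_{k-1}(\Delta_vg)\Big)^c\ll K^{2C}U_{2t}(g)^{c^2}.\end{aligned}$$
The last step uses that $\Delta_vg=0$ unless all $|v_i|<N$. Thus the right side of (3) is $\ll K^{2C+1}U_{2t+1}(f)^{c^2}$. ∎

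## 3. The bilinear estimate

The next proposition bounds a bilinear sum by a Gowers norm of its coefficient. It requires no cancellation from $F$, which is why arbitrary polynomials can be treated.

**Proposition 6.** *Let $F$ be as in Theorem 1, and fix $0<\delta\le1/2$. Let $M,N$ be integers, put $Y=MN$, and suppose $M,N\ge Y^\delta$. Let $m$ be uniform either on the integers or on the primes in $(M,2M]$. Let $\beta$ be 1-bounded and supported on $[1,N]$.*

*There are $t,c,C>0$, depending only on the bases, $D$ and $\delta$, such that for every integer $1\le L\le c\log Y$,*
$$\mathbb E_m\Big|\frac1N\sum_n\beta(n)F(mn)\Big|\ll(\log Y)^C\big(e^{-cL}+e^{CL}U_t(\beta)^c\big).$$
*If all $F_i$ are polynomial phases, the factor $(\log Y)^C$ can be omitted.*

*Proof.* **Step 1: an exponential sum.** Put $w(h)=(2N-|h|)_+/(2N)^2$. This probability measure satisfies $0\le\widehat w(\theta)\le\min(1,(N\|\theta\|)^{-2})$. Define
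$$\kappa(\theta)=\min_{d\ge1}\max(d,Y\|d\theta\|),\qquad\rho(\theta)^2=\sum_hw(h)\,|\mathbb E_me(mh\theta)|^2.$$
We claim that
$$\rho(\theta)\ll\kappa(\theta)^{-\delta/2}.\tag{4}$$

Dirichlet's theorem gives $\kappa\le Y^{1/2}$. It also gives a reduced fraction $a/d$ with $d\le2Y/\kappa$ and $|d\theta-a|\le\kappa/(2Y)$. The definition of $\kappa$ forces $d\ge\kappa$. As $j$ runs over an interval of length $d/2$, the points $j\theta$ are $1/(2d)$-separated modulo 1. Therefore
$$\frac1M\sum_{|j|\le M}\widehat w(j\theta)\ll\frac1M\Big(1+\frac Md\Big)\Big(1+\frac dN\Big)\ll\kappa^{-2\delta}.$$

Also $\sum_j\mathbb P(m-m'=j)^2\ll1/M$. For primes this is the standard upper-bound sieve estimate for additive energy. Since $\rho(\theta)^2=\mathbb E_{m,m'}\widehat w((m-m')\theta)$, Cauchy–Schwarz proves (4).

**Step 2: colouring the digits.** Let $B=\lceil1400D^2/\delta\rceil$. Fix one of the bases $q$, and take $\nu$ minimal with $q^\nu>2Y$. Taking $c$ small ensures $\nu\ge2BL$.

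The *depth* of a position $p\in[0,\nu)$ is $\min(p,\nu-1-p)$. Divide each of the halves $p<\nu/2$ and $p\ge\nu/2$ into intervals, called windows, as follows.

* The positions of depth less than $BL$ form an *end window*. Put $\ell_W=BL$.
* For $j\ge0$ and $0\le i<B$, the positions with depth in $[(B+i)2^jL,(B+i+1)2^jL)$, if there are any, form a window of *level* $j$ and *colour* $i$. Put $\ell_W=2^jL$.

Each window $W=[a_W,b_W)$ has length at most $\ell_W$. Unless $a_W=0$, both $a_W$ and $\nu-a_W$ are at least $\ell_W$.

There are $O(\log\nu)$ windows. Apply the definition of complexity in every base, extending the top window to infinity. On $[0,2Y]$, this writes $F$ as a sum of $(\log Y)^{O(1)}$ products $G_1\cdots G_k$, where $k=r\binom BD$. For polynomial phases there is just one product.

Each $G_s$ is 1-bounded and depends only on the digits, in one base, in a family $\mathcal W$ consisting of the end windows and all windows of $D$ specified colours. We extend $G_s$ to $\mathbb Z$ with period $q^\nu$. In Steps 3–5, fix one such family $\mathcal W$.

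**Step 3: few frequencies lie on major arcs.** Let $\Gamma\subset\mathbb R/\mathbb Z$ be the set of sums
$$\theta=\sum_{W\in\mathcal W}\xi_Wq^{-b_W},\qquad\xi_W\in\mathbb Z,\quad|\xi_W|<q^{6\ell_W}.$$
We claim that, for $T\ge1$,
$$\#\{\theta\in\Gamma:\kappa(\theta)\le T\}\le e^{O(L)}T^{\delta/4}.\tag{5}$$

Take the least $u=2^jBL$ with $j\ge4$ and $q^{u/(6D)}\ge16qT$. We show that every $\theta$ counted in (5) has a representation using only end windows and levels at most $j$. If $4u>\nu$, there are no other windows. Suppose therefore that $4u\le\nu$.

Some run of at least $B/(3D)$ consecutive colours is absent from $\mathcal W$. Thus each of $[u,2u)$ and $[\nu-2u,\nu-u)$ contains a gap of length at least $u/(3D)$ that meets no window of $\mathcal W$. Call the left endpoints of these gaps $g_1$ and $g_2$.

Let $g\in\{g_1,g_2\}$, and let $W\in\mathcal W$ have $b_W>g$. Then $b_W-g\ge u/(3D)$. If $W$ is not an end window, comparing depths gives
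$$B\ell_W\le2u+b_W-g\le7D(b_W-g).$$
Hence $6\ell_W\le(b_W-g)/2$. This also holds for the top end window, because $\nu-g\ge u\ge16BL$. The $b_W$ are distinct integers, so
$$\sum_{b_W>g}q^{6\ell_W-b_W}\le4q^{-g-u/(6D)}\le\frac{q^{-g}}{8T}.\tag{6}$$

Split the real sum defining $\theta$ as $\theta_1+\theta_2+\theta_3$, according as $b_W\le g_1$, $g_1<b_W\le g_2$, or $b_W>g_2$. Then $q^{g_1}\theta$ is congruent modulo 1 to $z=q^{g_1}(\theta_2+\theta_3)$, and $|z|\le1/(8T)$ by (6).

Choose $d\le T$ with $\|d\theta\|\le T/Y$. Then $|z|\le\|dz\|\le q^{g_1}T/Y$. Since $q^\nu\le2qY$, it follows that
$$|\theta_2+\theta_3|\le T/Y\le q^{u-\nu}/8\le q^{-g_2}/8.$$
By (6), also $|\theta_3|\le q^{-g_2}/8$. But $\theta_2\in q^{-g_2}\mathbb Z$, so $\theta_2=0$. This gives the required representation.

The end windows and the windows of level at most $j$ have $\sum\ell_W\le2BL+4Du/B$. By the minimality of $u$, the number of these representations is at most
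$$q^{14BL+28Du/B}\le e^{O(L)}T^{336D^2/B}.$$
This proves (5). Combining (4) and (5) over dyadic ranges of $\kappa$ gives
$$\sum_{\theta\in\Gamma}\rho(\theta)\le e^{O(L)}.\tag{7}$$

**Step 4: measures on shifts.** The Fejér kernel $\Phi_H(z)=\sum_{|\xi|<H}(1-|\xi|/H)e(\xi z)$ satisfies $0\le\Phi_H(z)\le1/(H\|z\|^2)$. For $x\in\mathbb Z$, put
$$\Psi(x)=\prod_{W\in\mathcal W}\Phi_{q^{6\ell_W}}(xq^{-b_W})=\sum_{\theta\in\Gamma}\psi(\theta)e(\theta x).$$
The coefficients are nonnegative. Since $\Psi\ge0$, we have $\psi(\theta)\le\psi(0)$. Define
$$\sigma_m(h)=\frac{w(h)\Psi(mh)}{Z_m},\qquad Z_m=\sum_\theta\psi(\theta)\widehat w(m\theta)\ge\psi(0).$$
This is a symmetric probability measure with nonnegative Fourier transform. Moreover,
$$\mathbb E_m\sigma_m(h)\le w(h)\sum_{\theta\in\Gamma}|\mathbb E_me(mh\theta)|.$$
Minkowski's inequality, the bound $w\le1/N$, and (7) now give
$$\sum_h(\mathbb E_m\sigma_m(h))^2\le e^{O(L)}/N.\tag{8}$$

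**Step 5: the shifts usually preserve the digits.** Deleting one factor of $\Psi$ cannot increase $Z_m$, by positivity of the Fourier coefficients. The pointwise bound for that factor therefore gives
$$\sigma_m\{h:\|mhq^{-b_W}\|>q^{-2\ell_W}\}\le q^{-2\ell_W}.$$

Outside this event, $mh$ is congruent modulo $q^{b_W}$ to an integer of modulus at most $q^{a_W-\ell_W}$. Consequently $mn$ and $m(n-h)$ have the same digits in $W$, unless $a_W>0$ and
$$\|mnq^{-a_W}\|\le q^{-\ell_W}.\tag{9}$$

Write $a=a_W$, $\ell=\ell_W$ and $H=\lceil q^{\ell/3}\rceil$. If $0<|\xi|<H$ and $1\le d\le q^{\ell/3}$, then $0<|d\xi|<q^a$. So $Y\|d\xi q^{-a}\|\ge Yq^{-a}\gg q^\ell$, and hence $\kappa(\xi q^{-a})\gg q^{\ell/3}$.

Take $n$ uniform in $[1,N]$, where $w\ge1/(4N)$. Majorizing the event (9) by a constant multiple of $\Phi_H/H$, we find that its probability over $(m,n)$ is
$$\ll\frac1H\sum_{|\xi|<H}\rho(\xi q^{-a})\ll q^{-\delta\ell/6}.$$
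(The bound is trivial for bounded $\ell$.) Summing over $W\in\mathcal W$ shows that $G_s(mn)=G_s(m(n-h))$ with probability $1-O(e^{-cL})$.

**Step 6: conclusion.** Construct $\sigma_{s,m}$ as above for each factor $G_s$. Up to an error of mean size $O(e^{-cL})$ over $m$, the sum $N^{-1}\sum_n\beta(n)\prod_sG_s(mn)$ equals
$$\frac1N\sum_n\beta(n)\,\mathbb E_{h_s\sim\sigma_{s,m}}\prod_sG_s(m(n-h_s)).$$
Replace $n$ by $n+\sum_sh_s$. The $s$-th factor then does not depend on $h_s$. Apply (2), average over $m$, and use Lemma 5 with (8). ∎

## 4. Proof of Theorem 1

Put $\mathcal L=\log X$ and
$$k=r(D+1),\qquad\gamma=\frac1{2D+2},\qquad U=X^{\gamma/(10\cdot2^k)}.$$
The subscripts $\le$ and $>$ denote truncation at $U$. Vaughan's identities are
$$\begin{aligned}\mu&=2\mu_\le-\mu_\le*\mu_\le*1+\mu_>*(\mu_>*1),\\ \Lambda&=\Lambda_\le+\mu_\le*\log-\mu_\le*\Lambda_\le*1+\mu_>*(\Lambda_>*1).\end{aligned}\tag{10}$$
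The first term in each line contributes $O(U)$.

**The last terms.** These contribute sums
$$\sum_{m>U}\alpha(m)\sum_{n>U}\mu(n)F(mn)1_{mn\le X},\qquad|\alpha(m)|\le\tau(m)+\log m,$$
where $\tau$ is the divisor function. Absorb the cutoff into $F$ as an additional factor, and split $m,n$ dyadically.

Apply Proposition 6 with $\beta$ the restriction of $\mu$ to an interval, and with $L$ a large multiple of $\log\mathcal L$. By (G), the resulting bound is smaller than any prescribed power of $1/\mathcal L$. The normalized inner sums are 1-bounded, and $\sum_{m\le2M}|\alpha(m)|^2\ll M\mathcal L^3$. Cauchy–Schwarz therefore bounds the total by $O(X\mathcal L^{-A})$.

**The middle terms: small denominators.** Let $Q=q_1\cdots q_r$. In $\mu_\le*\Lambda_\le*1$, delete from $\Lambda_\le$ the prime powers $p^j>\mathcal L^{A+1}$ with $p\mid Q$. This costs $O(X\mathcal L^{-A})$.

Expand all the middle terms using $1_{d\mid n}=d^{-1}\sum_{v\mid d}c_v(n)$. The result is
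$$\sum_{v\le U^2}(a_v+a'_v\log n)c_v(n),\qquad|a_v|+|a_v'|\ll\frac{\tau(v)\mathcal L^2}v.$$
For every $v$ that occurs, the part of $v$ composed of primes dividing $Q$ is at most $Q^2\mathcal L^{A+1}$.

For $v\le R$, the classical zero-free region for $\zeta$ gives the standard estimates
$$\sum_{\substack{d\le U\\v\mid d}}\frac{\mu(d)}d\ll e^{-c\sqrt{\mathcal L}},\qquad-\sum_{\substack{d\le U\\v\mid d}}\frac{\mu(d)\log d}d=\frac{\mu(v)}{\varphi(v)}+O(e^{-c\sqrt{\mathcal L}}).$$
In a triple convolution $\mu_\le*\lambda*1$, the coefficient of $c_v$ is
$$\sum_{b\le U}\frac{\lambda(b)}b\sum_{\substack{d\le U\\ v/(v,b)\,\mid\, d}}\frac{\mu(d)}d,$$
which is negligible by the first estimate. So the terms $v\le R$ give the stated main term for $\Lambda$, and a negligible contribution for $\mu$.

**The middle terms: large denominators.** By partial summation, it remains to prove, for $y\le X$, that
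$$\sum_{n\le y}g(n)F(n)\ll X\mathcal L^{-A-1},\qquad g=\sum_{R<v\le U^2}a_vc_v,\tag{11}$$
and likewise with $a_v'$. Note that $|g|\le\sum v|a_v|\ll U^3$.

In base $q_i$, cut the positions into $D+1$ consecutive intervals of length $\lfloor(\log_{q_i}X)/(D+1)\rfloor$, extending the last to infinity. Each factor in the definition of complexity ignores one interval. Thus $F$ is a sum of $O(1)$ products $G_1\cdots G_k$, where $G_s$ ignores one specified interval in one base $q_i$.

If this interval starts at position $a$, put $u_s=q_i^a$. Let $H=\lfloor X^\gamma\rfloor$. For $1\le h\le H$, we have $u_sh\ll X^{1-\gamma}$. Also $G_s(n+u_sh)=G_s(n)$ unless a carry leaves the ignored interval, which happens for $O(X^{1-\gamma})$ integers $n\le2X$.

Shift $n$ by $\sum_su_sh_s$, with the $h_s$ uniform in $[1,H]$, and remove $u_sh_s$ from the argument of $G_s$. By (1) and Hölder, the sum in (11) is $\ll X\mathcal S^{1/2^k}+U^3X^{1-\gamma}$, where
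$$\mathcal S=\mathbb E_{n\le X}\mathbb E_{h^0,h^1}\prod_\omega g\Big(n+\sum_su_sh_s^{\omega_s}\Big).$$

Expand each copy of $g$ into frequencies $\theta_\omega$ of exact denominator $v_\omega$, and let $V=\operatorname{lcm}(v_\omega)\le U^{2^{k+1}}$. The resulting exponential has average $O(V/H)$ unless, in $\mathbb R/\mathbb Z$,
$$\sum_\omega\theta_\omega=0,\qquad u_s\sum_{\omega_s=0}\theta_\omega=u_s\sum_{\omega_s=1}\theta_\omega=0\quad(1\le s\le k).\tag{12}$$
The tuples failing (12) contribute $O(U^{5\cdot2^k}/H)=O(X^{-\gamma/2})$.

Fix the $v_\omega$, and let $V_0$ be the part of $V$ coprime to $Q$. Suppose that $p^j$ exactly divides $V_0$. The first equation in (12) forces at least two of the $v_\omega$ to be divisible by $p^j$. Choose a coordinate $s$ in which these two indices differ. Since $p\nmid u_s$, the last two equations determine the $p$-primary components of these two frequencies from the others.

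Hence (12) has at most $V_0^{-2}\prod_\omega v_\omega$ solutions. Since $V/V_0\le(Q^2\mathcal L^{A+1})^{2^k}$,
$$\mathcal S\ll\mathcal L^{O_A(1)}\sum_{V>R}\frac{\tau(V)^{2^{k+1}}}{V^2}+X^{-\gamma/2}\ll\mathcal L^{O_A(1)}R^{-1/2}.$$
Taking $A'$ large proves (11), and with it Theorem 1. ∎

**The qualitative result without [L].** Suppose the $F_i$ are polynomial phases. The identity $\mu\log=-\Lambda*\mu$ gives
$$\mathcal L\sum_{n\le X}\mu(n)F(n)=-\sum_{X^\delta<p\le X^{1-\delta}}\log p\sum_{n\le X/p}\mu(n)F(pn)+O(\delta X\mathcal L+X).$$
For $p\in(M,2M]$, round $X/p$ to a multiple of $\delta X/M$. This costs $O(\delta X)$ and leaves $O(1/\delta)$ choices of $\beta$. Apply Proposition 6 over primes, without its logarithmic factor, and use $U_t(\mu1_I)=o(1)$ from [GT, GTZ]. Letting $X\to\infty$, then $L\to\infty$, then $\delta\to0$, gives $\sum_{n\le X}\mu(n)F(n)=o(X)$ uniformly in $F$.

## 5. Uniformity of block-additive functions

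We turn to Theorem 2. Auxiliary notation starts afresh.

Give $K\otimes\mathbb R$ the norm $|z|=\max_\sigma|\sigma z|$, over the embeddings $\sigma:K\to\mathbb C$. This norm is submultiplicative, $|q^{-1}|<1$, and nonzero elements of $\mathcal O$ have norm at least 1.

Words are written with the least significant digit first. Put $[w]=\sum w_jq^j$. We identify $\mathcal D^\ell$, the set $\mathcal N_\ell=\{[w]:w\in\mathcal D^\ell\}$, and $\mathcal O/q^\ell\mathcal O$. For $x\in\mathcal M$, write
$$xq^{-a}=T_a(x)+y_a(x),\qquad y_a(x)=\sum_{j<a}\varepsilon_j(x)q^{j-a},\qquad T_a(x)\in\mathcal M.\tag{13}$$

The $y_a(x)$ are uniformly bounded, and bounded subsets of $\mathcal M$ are finite. It follows that $x$ has $O(\log(2+|x|))$ digits. It also follows that a sum of at most $k+1$ elements of $\mathcal N_a$ lies in $\mathcal N_{a+\lambda}$, for some $\lambda=\lambda(k)$.

Fix $t$ at least as large as all the block lengths, and so large that in each of our systems
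$$|y_a(x)-[s]q^{-t}|\le1/10\tag{14}$$
whenever $s$ is the word of $t$ digits of $x$ preceding position $a$. For $s\in\mathcal D^t$, let $f(s;w)$ be the sum of $\phi$ over the blocks of $sw$ that end in $w$.

**Lemma 7.** *Suppose that $f$ is block-additive but not additive modulo 1. Fix $k\ge1$ and $s,s'\in\mathcal D^t$. On $\mathcal O/q^\ell\mathcal O$, put $g(w)=e(f(s;w))\,1[w\text{ ends in }s']$. Then, for some $c>0$,*
$$\mathbb E_{x_0,\dots,x_k}\prod_{\omega\in\{0,1\}^k}\mathcal C^{|\omega|}g\Big(x_0+\sum_i\omega_ix_i\Big)\ll e^{-c\ell}.$$

*Proof.* We have $f(qx)=f(x)$, and $f(x+q^ay)=f(x)+f(y)$ for $x\in\mathcal N_{a-t}$.

Suppose that all $k$-fold differences of $f$ vanish modulo 1. The same then holds for $x\mapsto\partial(x,y)$, where $\partial(x,y)=f(x+y)-f(x)-f(y)\bmod1$. Such a function is determined by its values on the finite set of $x$ whose coordinates in a fixed integral basis lie in $[0,k)$. (For $\mathbb Z$, use the basis 1.)

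For large $a$, we have $\partial(x,q^ay)=0$ for all $x$ in this set and all $y$. Hence this holds for all $x,y$. But then $\partial(x,y)=\partial(q^ax,q^ay)=0$, a contradiction.

So there are $b$ and $a_0,\dots,a_k\in\mathcal N_b$ such that, with $a_\omega=a_0+\sum_i\omega_ia_i$,
$$\alpha=\sum_\omega(-1)^{|\omega|}f(a_\omega)\notin\mathbb Z.$$

Put $P=\lambda+t$. In $[0,\ell-t)$, choose $\gg\ell$ disjoint segments of length $2P+b$. Call a segment *special* if either all the $x_i$ have only zeros there, or each $x_i$ has the digits of $q^Pa_i$ there. Segments are special independently, each with a fixed probability $p>0$.

Condition on the set of special segments and on all digits outside them. The two alternatives in these segments are then independent fair choices. By the choice of $P$, switching from the first alternative to the second inserts the word of $a_\omega$ into $x_0+\sum_i\omega_ix_i$, with at least $t$ zeros on each side, and changes no other digit. It therefore multiplies the product by $e(\alpha)$.

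The average is thus at most $(1-p+p|\cos\pi\alpha|)^{\#\text{segments}}$. ∎

## 6. Constructing shifts

**Lemma 8.** *Let $\Gamma$ be a full lattice in an $n$-dimensional real normed space, and let $\epsilon>0$ be sufficiently small. Let $\theta,z$ be vectors and $0<\beta\le1$. Suppose that $\|\xi(\theta)\|\ge\beta$ for every $\xi$ in the dual lattice with $|\xi|\le\epsilon^{-4}$ and $\xi(z)\notin\mathbb Z$. Then $h\theta$ is within $\epsilon$ of $z+\Gamma$ for some integer $h$ with $|h|\le\epsilon^{-4n}/\beta$.*

Any fixed norm may be used on the dual space.

*Proof.* Take coordinates in which $\Gamma=\mathbb Z^n$. Put $R=\lceil\epsilon^{-3}\rceil$ and $\Psi(x)=\prod_i\cos^{2R}(\pi x_i)$. Its Fourier coefficients are nonnegative, sum to 1, and are supported on $|\xi|\ll R$. The constant coefficient is at least $(2R+1)^{-n}$.

Let $h$ be the difference of two independent uniform integers in $[1,H]$, where $H=\lceil(2R+1)^n/\beta\rceil$. Frequencies with $\xi(z)\in\mathbb Z$ contribute nonnegatively to $\mathbb E\Psi(h\theta-z)$. Hence
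$$\mathbb E\Psi(h\theta-z)\ge(2R+1)^{-n}-(2H\beta)^{-2}\ge\tfrac34(2R+1)^{-n}.$$
At distance at least $\epsilon$ from $\Gamma$ we have $\Psi\le e^{-c/\epsilon}$, which is smaller. ∎

Let $\operatorname{ht}$ denote the absolute logarithmic height. We use (E) in the following form.

**(E′)** *Fix the field, $S$ and $n$. Suppose that $\sum_{i=0}^na_iu_i=0$, where the $u_i$ are $S$-units and the $a_i$ are nonzero algebraic integers whose conjugates have modulus at most $R$, with $R\ge2$. Then $\operatorname{ht}(u_i/u_0)\ll\log R$ for some $i\ne0$.*

To deduce this, pass to a minimal vanishing subsum containing the index 0, and put $x_i=a_iu_i$. The double product in (E) is at most $R^{n+1}$. So $H(\mathbf x)\le R^{2n+2}$ apart from finitely many points. Finally, $\operatorname{ht}(u_i/u_0)\le\log H(\mathbf x)+2\log R$.

Now assume the hypotheses of Theorem 2. Write $q=q_1$ and $F(n)=e(\sum_if_i(n)+\vartheta n)$. The product $F(mn)\overline{F(m'n)}$ involves $2r$ digit strings: those of $mn$ and of $m'n$ in each system.

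Take integer constants $2\le A<E$ and $T>E+A$. Let $\ell$ be large and put $J=E\ell$. Cut the positions $[0,T\ell)$ of each string into windows of length $\ell$, with one exception. In the string of $mn$ in system 1, cut $[J-A\ell,J+A\ell)$ into just three windows:
$$W_-=[J-A\ell,J),\qquad W_0=[J,J+\ell),\qquad W_+=[J+\ell,J+A\ell).$$
Call all other windows *far*. A window $W$ has a base $q_W$, a ring $\mathcal O_W$, and a multiplier $m_W\in\{m,m'\}$.

An integer $h$ **acts as $z$ on $W=[a,b)$** if $m_Whq_W^{-a}$ is within $e^{-\ell}$ of $z+q_W^{b-a}\mathcal O_W$.

**Lemma 9.** *There are $A,E,C,c>0$, depending only on the systems, with the following property. Let $\ell$ be large and $M\ge e^{3CJ}$. For all but $O_T(M^2e^{-c\ell})$ pairs $m,m'\in(M,2M]$, the following holds.*

*For every window $W\ne W_0$ and every $v\in\mathcal N_\ell\subset\mathcal O_1$, there is an integer $h_W(v)$ of modulus at most $e^{3CJ}$ which:*

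* *acts as $v$ on $W_0$;*
* *acts as $0$ on $W$ if $W\ne W_+$, and as $vq^{-\ell}$ on $W$ if $W=W_+$.*

*If the strings of $m'n$ are omitted, the conclusion holds for $m=1$.*

*Proof.* **Reduction to inequalities.** Put $Q_*=e\max_i|q_i|$ and $C_1=8\log Q_*$. For a far window $W=[a,b)$, use Lemma 8 in the lattice $\mathcal O_1\times\mathcal O_W$, with
$$\theta=(mq^{-J-\ell},m_Wq_W^{-b}),\qquad z=(vq^{-\ell},0),\qquad\epsilon=Q_*^{-\ell}.$$
For $W_\pm$, use it in $\mathcal O_1$, with
$$\theta=mq^{-J-A\ell},\qquad z=vq^{-A\ell},\qquad\epsilon=Q_*^{-2A\ell}.$$
Its conclusions give the required actions. For $W_\pm$, this is because
$$mh\in vq^J+q^{J+A\ell}\mathcal O_1+q^{J-A\ell}\zeta\quad\text{with }|\zeta|\le e^{-\ell}.$$

Identify the dual lattices with the trace duals $\mathcal O_i^\vee$, and put $R=e^{C_1A\ell}$. The hypotheses of Lemma 8 follow from inequalities
$$\|m\gamma+\chi\|\ge\beta.\tag{15}$$
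Here $\chi$ is zero or of the form $m'\operatorname{Tr}(\xi'q_W^{-b})$. The number $\gamma$ has one of two forms:

* **(a)** $\operatorname{Tr}(\xi q^{-j})$, with $j\in\{J+\ell,J+A\ell\}$ and $0<|\xi|\le R$.
* **(b)** $\operatorname{Tr}(\xi q^{-j})+\operatorname{Tr}(\xi'q_W^{-b})$, with $j=J+\ell$ and $0<|\xi|,|\xi'|\le e^{C_1\ell}$, where $W$ is a far window in a string of $mn$.

If $d$ is the largest degree of the fields, there are $O_T(R^{2d})$ such inequalities.

**Non-vanishing.** Suppose that $\gamma=0$. Expand the traces and clear a fixed denominator. Choose a number field and a set $S$ for which all conjugates of the bases are $S$-units. Apply (E′) with $u_0=\sigma(q)^{-j}$, for one embedding $\sigma$.

Some ratio $u_i/u_0$ then has height $O(A\ell)$ in case (a), or $O(\ell)$ in case (b). The implied constants depend only on the systems. There are three possibilities for $u_i$.

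* It is $\sigma'(q)^{-j}$ with $\sigma'\ne\sigma$. By hypothesis 1, $\sigma q/\sigma'q$ is not a root of unity. The height is therefore $\gg E\ell$.
* It is $\sigma'(q_W)^{-b}$, from another system. By hypothesis 2, $\sigma q$ and $\sigma'q_W$ are multiplicatively independent. Their vectors in the logarithmic lattice of $S$-units are linearly independent, so the height is again $\gg E\ell$.
* It is $\sigma'(q)^{-b}$, from a far window of system 1. This occurs only in case (b). The height is at least $|j-b|\operatorname{ht}(q)\ge A\ell\operatorname{ht}(q)$.

Choosing $A$ large, and then $E$ large, excludes all three. So $\gamma\ne0$.

**A quantitative form.** Choose $0<a_0\le a_1$ with $|q_i^{-1}|\le e^{-a_0}$ and $|\operatorname{N}(q_i)|\le e^{a_1}$ for all $i$. Put
$$c_0=\frac{a_0^2}{4a_1},\qquad C=2a_1+\frac{3a_1^2}{a_0}.$$
Increase $E$ so that $(2dR)^{4d}\le e^{c_0J}$. We claim that for each $\gamma$ there is a positive integer $Q\le e^{CJ}$ with
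$$e^{-CJ}\le\|Q\gamma\|\le e^{-c_0J}.\tag{16}$$

Write $\gamma=\gamma_1+\gamma_2$ for the two traces, taking $\gamma_2=0$ and $b=0$ in case (a). The numbers $\operatorname N(q)^j\gamma_1$ and $\operatorname N(q_W)^b\gamma_2$ are integers. Also $\gamma_1\ne0$, by case (a). Since $J\le j\le2J$,
$$e^{-2a_1J}\le|\gamma_1|\le\tfrac12e^{(c_0-a_0)J},\qquad|\gamma_2|\le\tfrac12e^{c_0J-a_0b}.$$

If $b\le a_0J/(2a_1)$, take $Q=|\operatorname N(q_W)|^b\le e^{a_0J/2}$. Then $Q\gamma\equiv Q\gamma_1\pmod1$, and (16) follows.

Otherwise take $Q=1$. The upper bound follows from the displayed estimates. If $b\le3a_1J/a_0$, then $\gamma$ is a nonzero rational with denominator at most $e^{CJ}$. If $b$ is larger, then $|\gamma_2|\le|\gamma_1|/2$. Both cases give the lower bound.

**Counting exceptions.** Take $\beta=\frac12e^{-2CJ}$. By (16), $\|\gamma\|\ge\beta$, which handles $m=1$.

In general, fix $m'$ and one inequality (15). If distinct $m_1,m_2$ both violate it, then $\|(m_1-m_2)Q\gamma\|<\|Q\gamma\|$. This forces $|m_1-m_2|>e^{c_0J}/2$. So each inequality excludes $O(Me^{-c_0J})$ values of $m$, and together they exclude $O_T(Me^{-c_0J/2})$.

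For the remaining pairs, Lemma 8 gives shifts of modulus at most $R^{2d}/\beta\le e^{3CJ}$. ∎

## 7. Proof of Theorem 2

The next lemma handles carries exactly, by summing over a bounded number of digits at each cut. No information about the boundary of the fundamental tile is needed.

**Lemma 10.** *Suppose that the shifts in Lemma 9 exist. Let $v_W$, for $W\ne W_0$, be independent and uniform in $\mathcal N_\ell$, and put $n'=n+\sum_Wh_W(v_W)$. Suppose that always $n'\ge0$ and that all strings of $mn'$ and $m'n'$ have at most $T\ell-t$ digits. Then*
$$\mathbb E_vF(mn')\overline{F(m'n')}\ll e^{-c\ell}.$$
*The constants are independent of $m,m',n,\vartheta$. The same bound holds for $\mathbb E_vF(n')$ in the case $m=1$.*

*Proof.* Let $k$ be the number of variables, so that $2\le k\le2rT$. Split the average according to the last $t$ digits $s^*$ of $v_{W_+}$. For $W=[a,b)$, define
$$z_W=\begin{cases}m_W(n'-h_W(v_W))q_W^{-a},&W\ne W_0,W_+,\\ m(n'-h_W(v_W))q^{-a}+[s^*]q^{-t},&W=W_+,\\ mnq^{-J}+\sum_{W'\ne W_0}v_{W'},&W=W_0.\end{cases}$$
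For $W\ne W_0$, this does not depend on $v_W$. Suppose that $v_{W_+}$ ends in $s^*$. By Lemma 9 and (14), for large $\ell$, each $z_W$ is then within $1/5$ of $m_Wn'q_W^{-a}$ modulo $q_W^{b-a}\mathcal O_W$.

In each system, choose a rounding map $\lfloor\cdot\rceil:K\otimes\mathbb R\to\mathcal O$ that commutes with translation by $\mathcal O$ and vanishes on $|z|<1/2$. For $s\in\mathcal D^t$, let $w_W(s)$ be the word representing
$$\lfloor z_W-[s]q_W^{-t}\rceil\pmod{q_W^{b-a}}.$$
By (13) and (14), if $s$ is the true word preceding $W$, then $w_W(s)$ is the true word in $W$.

Consider one string, representing the number $x$, with consecutive windows $I_1,\dots,I_p$. Let $s_0$ be the zero word. Then
$$e(f(x))=\sum_{s_1,\dots,s_p\in\mathcal D^t}\ \prod_{j=1}^pe\big(f(s_{j-1};w_{I_j}(s_{j-1}))\big)\,1[w_{I_j}(s_{j-1})\text{ ends in }s_j].$$
Indeed, induction on $j$ shows that only the true words $s_j$ contribute.

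Multiply these identities, or their conjugates, over all strings. We obtain $O_T(1)$ terms. In each term, the factor belonging to $W\ne W_0$ does not depend on $v_W$. The factor belonging to $W_0$ is $g(x_0+\sum_Wv_W)$, with $g$ as in Lemma 7 and $x_0$ independent of $v$.

The linear phase and the condition involving $s^*$ are products of functions of single variables. Since $k\ge2$, they can be absorbed into the factors $b_s$ of (1). The right side of (1) is then exactly the average in Lemma 7. ∎

Fix $0<\delta\le1/2$, and take $\ell=\lfloor\delta\log X/(6CE)\rfloor$. The total shift is $O(X^{\delta/2})$. Choose the constant $T>E+A$ so that all integers in $[0,8X]$ have at most $T\ell-t$ digits in each system.

Averaging over shifts changes the sum of a 1-bounded function over an interval by $O(X^{\delta/2})$. At the same cost we may discard the $n$ for which $n'$ could be negative. Lemmas 9 and 10 therefore give two estimates.

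**Linear sums.** Take $m=1$ and $\delta=1/2$. For some $0<\eta_0\le1$,
$$\sum_{n\le y}F(n)\ll X^{1-\eta_0}\qquad(y\le X),\tag{17}$$
uniformly in $\vartheta$. Detecting divisibility by additive characters gives the same bound for the sum over multiples of any positive integer.

**Bilinear sums.** Suppose that $M,N\ge X^\delta$ and $MN\le X$. There is $\eta_1=\eta_1(\delta)>0$ such that, for all but $O(M^2X^{-\eta_1})$ pairs $m,m'\in(M,2M]$,
$$\sum_{n\in I}F(mn)\overline{F(m'n)}\ll NX^{-\eta_1}$$
for every interval $I\subset(N,2N]$. Cauchy–Schwarz in $n$ then gives, for 1-bounded coefficients,
$$\sum_{\substack{M<m\le2M,\ N<n\le2N\\mn\le X}}\alpha_m\beta_nF(mn)\ll X^{1-\eta_1/2}.\tag{18}$$

Now apply (10) with $U=X^{\eta_0/4}$. By (17) and partial summation, the terms other than the last contribute $O(U^2X^{1-\eta_0}\log^2X)$. For the last terms, use (18) with $\delta=\eta_0/4$, dyadic decomposition, and the divisor bound. This proves Theorem 2. ∎

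## 8. The corollaries

*Proof of Corollary 3.* By orthogonality and partial summation, it suffices to bound $\sum_{n\le X}\Lambda(n)e(\sum_i\alpha_is_{q_i}(n))$ whenever some $(q_i-1)\alpha_i\notin\mathbb Z$.

Group the bases by multiplicative dependence. The bases in one class have a common power, and the corresponding sum $f=\sum\alpha_is_{q_i}$ is block-additive in that base. Different classes give multiplicatively independent bases.

Choose a class containing an index with $(q_i-1)\alpha_i\notin\mathbb Z$. Let $n=q_{i_0}$ be the smallest such base in this class. Summing over the class,
$$nf(1)-f(n)=\sum_i\alpha_i(n-s_{q_i}(n))\equiv(q_{i_0}-1)\alpha_{i_0}\not\equiv0\pmod1.$$
Indeed, larger bases contribute zero, and smaller bases contribute integers because $q_i-1$ divides $n-s_{q_i}(n)$. So $f$ is not additive modulo 1, and Theorem 2 applies. ∎

*Proof of Corollary 4.* Suppose that $hf$ is additive modulo 1 for some integer $h\ne0$. Since $f(qx)=f(x)$, it factors through the finite group $\mathcal O/(q-1)$. All values of $f$ are then rational, a contradiction.

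Theorem 2 therefore applies to every $hf$. Rational values of $\vartheta$ detect residue classes, and Weyl's criterion gives the first assertion.

A Galois field with an inert prime is cyclic. By the Kronecker–Weber theorem, its inert primes are, up to a finite set, the primes in a union of reduced residue classes. This gives the second assertion. ∎

Corollary 4 applies, for example, to the Gaussian bases $-a+i$ with $a\ge2$ and digits $0,\dots,a^2$, and to the binary base $(-1+\sqrt{-7})/2$.

Knuth's base $q=-1+i$ is degenerate, but the conclusions for the digit sum and the Rudin–Shapiro function still hold. Here $q^4=-4$, $2=q^2+q^3$ and $3=1+q^2+q^3$. So on $\mathbb Z$ both functions are block-additive in base $-4$ with digits $\{0,1,2,3\}$, and both take the value 1. Corollary 4 in that base applies to their irrational multiples, in particular along the inert primes $p\equiv3\pmod4$.
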